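\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sm}{\mathsf m}
\newcommand{\eps}{\epsilon}
\title[Infinite growth for the fractional NLS]{Infinite growth of Sobolev norms for the periodic fractional cubic NLS in 1D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the defocusing equation
\[
i\partial_tu+(-\Delta)^\alpha u=-|u|^2u
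\]
on the circle. For every $\frac12<\alpha<1$ and all sufficiently large $s$, we construct solutions with arbitrarily small data in $H^s(\T)$ whose $H^s(\T)$ norm tends to infinity. There is no potential, forcing or external parameter. The proof builds a sequence of partially hyperbolic invariant tori of increasing dimension and connects them by Arnold diffusion.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the long time behavior of solutions to
\begin{equation}\label{fnls}
\begin{cases}
i\partial_tu+(-\Delta)^\alpha u=-|u|^2u,\\
u(x,0)=u_0(x)\in H^s(\T),
\end{cases}\tag{fNLS}
\end{equation}
where $\T=\R/2\pi\Z$, $\frac12<\alpha<1$, and $(-\Delta)^\alpha$ has symbol $|k|^{2\alpha}$. Conservation of mass and energy keeps the $H^\alpha$ norm bounded. We show that higher norms can diverge.

The Cauchy problem is well understood. Local well-posedness for $s\ge\frac{1-\alpha}2$ is due to \cite{DET,CHKL}, and Megretski and Skouloudis \cite{MS} obtained global well-posedness in the same range, with polynomial bounds below the energy space. For polynomial bounds above the energy space see \cite{Thi,EGT}. Whether growth actually occurs is the analogue of a problem of Bourgain \cite{Bou}. For the defocusing fractional equation the question was asked by G\'erard; see \cite[\S1.2]{Ch1}.

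When $\alpha=1$ the equation is integrable and its Sobolev norms stay bounded. When $\alpha=\frac12$ there is no dispersion, and Chen \cite{Ch1} constructed growing solutions from the Szeg\H o dynamics of G\'erard and Grellier \cite{GG}. Maspero and Murgante \cite{MM} obtained large finite growth for a quasilinear equation with sublinear dispersion. For the cubic NLS on $\T^2$, large finite growth was proved in \cite{CKSTT,GuKa} and infinite growth by Chen \cite{Ch2}; see also \cite{Hani,HPTV}. We know of no earlier construction of an unbounded orbit of \eqref{fnls} with $\frac12<\alpha<1$. Our result is the following.

\begin{theorem}\label{main}
Let $\frac12<\alpha<1$. There is $s_0=s_0(\alpha)$ such that for every $s\ge s_0$ and $\delta>0$, \eqref{fnls} has a global solution with
\[
\|u(0)\|_{H^s}<\delta,\qquad \lim_{t\to+\infty}\|u(t)\|_{H^s}=\infty .
\]
More precisely, for every sufficiently small constant $c>0$, every $H^s$ neighborhood of $c$ contains a datum with the following property: there are $k_j\in\Z$ and $t_j>0$ such that $|k_j|^s|\hat u(t,k_j)|\ge j$ for all $t\ge t_j$ and all $j\ge1$.
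\end{theorem}

We do not optimize $s_0$, we obtain no rate of growth, and we do not claim that the data are $C^\infty$.

The difficulty is that all four-wave resonances of \eqref{fnls} are trivial. The first resonant term is $-\frac12\sum|\hat u(k)|^4$. It is definite and much larger than any term that exchanges energy between modes, so an exchange detunes itself almost at once. We overcome this by using two groups of modes. The first, at frequency $N_0$, forms a pendulum. The second, at frequency $N\gg N_0$, forms a chain of resonances that can carry energy upwards. The pendulum is fast compared with the detuning of the chain. Each excursion along its separatrix advances the chain by a tiny amount, and the timing of the excursions can be chosen so that these amounts add up. The orbit then converges to an exact invariant torus with large $H^s$ norm, near which the construction is repeated.

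The mechanism is that of Arnold \cite{Arn}, and our shadowing argument is a version of the method of covering relations \cite{ZG}. Arranging resonances in generations goes back to \cite{CKSTT}. Adding modes to a KAM torus is in the spirit of \cite{Pos,BB,BGR}. The outline of the induction, in which each solution converges to a torus and its decaying part is restored after the next insertion, is that of \cite{Ch2}. There the tori come from an integrable subsystem and the transfer from four-wave resonances; neither is available here.

In \S\ref{s2} we set up notation and define the tori. In \S\ref{s3} we choose the resonant frequencies, in \S\ref{s4} we compute normal forms, and in \S\ref{s5} we prove Theorem \ref{main}.

\section{Preliminaries and Notation}\label{s2}
Put $a=2\alpha\in(1,2)$ and $\omega(k)=|k|^a$. Write $u=\sum u_ke^{ikx}$ and $M=\sum|u_k|^2$. Replacing $u$ by $e^{2iMt}\bar u$, we study
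\begin{equation}\label{pde}
i\partial_tu=\omega(D)u+(|u|^2-2M)u ,
\end{equation}
which is $i\dot u_k=\partial_{\bar u_k}H$ for
\[
H=\sum_k\omega(k)|u_k|^2-\frac12\sum_k|u_k|^4+\frac12\sum_{\substack{k_1+k_3=k_2+k_4\\k_1\ne k_2,k_4}}u_{k_1}\bar u_{k_2}u_{k_3}\bar u_{k_4}.
\]
For $s\ge\alpha$ the flow is global and continuous on $H^s$ \cite{DET,MS}. For sequences we write $\|z\|_s=\sum\langle j\rangle^s|z_j|$.

\subsection{Hamiltonians}
We use angles $\theta\in\T^d$, conjugate actions $y$, and \emph{normal variables} $z$. The latter are complex \emph{elliptic} variables $z_j$, indexed by all but finitely many integers, and finitely many real \emph{hyperbolic} pairs $(p_i,q_i)$. Hamilton's equations are $\dot F=\{F,\cH\}$, with $\dot\theta=\partial_y\cH$, $i\dot z_j=\partial_{\bar z_j}\cH$ and $\dot q_i=\partial_{p_i}\cH$.

Each angle has an integer label $\mathsf k_i$. The functions $e^{-i\theta_i}$ and $z_j$ have charge $1$ and momentum $\mathsf k_i$ and $j$ respectively. Their conjugates have opposite charge and momentum, and $y,p,q$ have none. A function is \emph{invariant} if all its monomials have zero charge and momentum. In counting degrees, $y$ has degree $2$ and normal variables have degree $1$.

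Let $z_\nu$ run over $z_j,\bar z_j,p_i,q_i$, and expand $F=\sum e^{-in\cdot\theta}F_{n,\nu_1\dots\nu_l}(y)z_{\nu_1}\cdots z_{\nu_l}$ with symmetric kernels. Given strip widths $\rho_i$, a complex action domain $D$ and a radius $\varrho$, set
\[
\|F\|=\sum_{n,l}e^{\sum\rho_i|n_i|}\varrho^l\sup_{y\in D}\sup_{\nu}|F_{n,\nu_1\dots\nu_l}(y)| .
\]
This norm is submultiplicative. In an invariant monomial, the index of one elliptic variable is determined, up to sign, by the other factors. So if $G$ is invariant, the kernel of $\{F,G\}$ involves no infinite sum over indices, and Cauchy's estimates give
\begin{equation}\label{bracket}
\|\{F,G\}\|'\lesssim\delta^{-2}\mathfrak r^{-1}\|F\|\,\|G\|.
\end{equation}
Here the prime indicates a domain shrunk by the factor $1-\delta$, and $\mathfrak r$ is the smallest of $\varrho^2$ and the action radii. As usual, the Lie series of $G$ converges if $\|G\|\ll\delta^2\mathfrak r$. We shrink domains by constant factors without comment.

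Let $\sm(j)=\langle j\rangle^s\min(\langle j\rangle,R)$ with $1\le R\le\infty$, and $\|z\|_\sm=\sum\sm(j)|z_j|$. By Young's inequality, the normal part of the vector field of an invariant $G$ obeys the tame bound
\begin{equation}\label{tame}
\|X_G\|_\sm\lesssim\mathfrak r^{-1}\|G\|\big(\max_i\sm(\mathsf k_i)+\|z\|_\sm\big)\qquad\text{for }\|z\|_0\le\varrho/4,
\end{equation}
uniformly in $R$. Its derivatives obey the corresponding tame bounds.

\subsection{Charts}
Let $F^{[j]}$ be the part of $F$ whose monomials contain $z_j$ or $\bar z_j$, and let $F^{(j)}$ be the part whose monomials contain both.

\begin{definition}
A \emph{chart} is an analytic symplectic local diffeomorphism $(\theta,y,z)\mapsto(u_k)\in\ell^1$, defined near $y=z=0$, with the following properties. The function $\cU=\sum u_k$ has finite norm and charge $1$, and $u_k$ is its part of momentum $k$. Up to a constant, $H$ becomes
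\[
\cH=\mathcal N+\cP,\qquad\mathcal N=\xi\cdot y+\sum\Omega_j|z_j|^2+\sum\lambda_ip_iq_i,\qquad\lambda_i>0 .
\]
Define the \emph{divisor} $\Delta$ of a monomial $\mathfrak m$ by $i\{\mathfrak m,\mathcal N\}=\Delta\mathfrak m$. We require:
\begin{itemize}
\item[(H1)] $\cP$ is invariant, has finite norm and degree at least $3$, and has no terms $e^{-in\cdot\theta}y_iz_\nu$. The average of its $y^2$ part is $\frac12y\cdot Ay$ with $A$ negative definite.
\item[(H2)] For some $\gamma,\tau>0$, $|n\cdot\xi|\ge\gamma|n|^{-\tau}$ for all $n\neq0$. Every invariant monomial $e^{-in\cdot\theta}\mathfrak m$, with $\mathfrak m$ a product of at most two normal variables, has $|\Delta|\ge\gamma\langle n\rangle^{-\tau}$, unless $n=0$ and $\mathfrak m$ is $1$, $|z_j|^2$ or $p_iq_i$.
\item[(H3)] $\Omega_j-\omega(j)$ is bounded, and as $|j|\to\infty$,
\[
\|(\cP+\tfrac12|z_j|^4)^{(j)}\|\to0,\qquad\|(\cU-z_j)^{[j]}\|\to0 .
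\]
\end{itemize}
The \emph{torus} of the chart is the image of $\{y=z=0\}$.
\end{definition}

\begin{lemma}\label{H3}
The limits in (H3) are preserved by a convergent Lie transform whose generator $\chi$ is obtained by dividing terms of $\cP$, at most quadratic in $z$, by their divisors. They are also preserved by changes of finitely many variables and by norm limits.
\end{lemma}
\begin{proof}
Fix a harmonic $n$. A monomial of $\chi$ containing a large index $j$ either contains $|z_j|^2$, and is small by (H3), or has a divisor tending to infinity with $j$, because $a>1$. By dominated convergence, $\|\chi^{[j]}\|\to0$. In a monomial of $\{F,\chi\}$, either some factor of index $j$ comes from $\chi$, or all of them come from $F$. Also $\{|z_j|^4,\chi\}=\{|z_j|^4,\chi^{[j]}\}$, and $\{\mathcal N,\chi\}$ consists of terms of $\cP$. Summing the Lie series gives the first claim. The others are immediate.
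\end{proof}

The first chart comes from a small constant $c>0$. With $u_0=\sqrt{c^2+y}\,e^{-i\theta}$ and $u_j=z_j$ for $j\neq 0$, the part of $H$ of degree two is
\[
-c^2y+\sum_{j\neq0}\big(\omega(j)|z_j|^2+c^2\operatorname{Re}(e^{2i\theta}z_jz_{-j})\big).
\]
It is diagonalized by the flow of $\sum t_j\operatorname{Im}(e^{2i\theta}z_jz_{-j})$, with $t_j=O(c^2/\omega(j))$. This gives a chart with $\xi=-c^2$, $A=-1$ and $\Omega_j=\sqrt{\omega(j)^2+2c^2\omega(j)}-c^2$.

\subsection{Stable fibers and essential maps}
Let $\lambda_*$ be the smallest of the $\lambda_i$. A solution is \emph{attracted} by a chart if its $\ell^1$ distance to some orbit on the torus is $O(e^{-\lambda_*t/2})$ as $t\to+\infty$. If there are no hyperbolic variables, we require it to lie on the torus.

\begin{lemma}\label{fiber}
For each chart there are $\delta_*,C>0$ with the following property. Let $v(t)$, $t\ge0$, be a solution with $|y|+\|z\|_0\le\delta_*$, and let $|p^0|\le\delta_*$. There is a unique solution $v'$ such that $v'(0)-v(0)$ has $p$-component $p^0$ and $|v'-v|\le C\delta_*e^{-\lambda_*t/2}$. It satisfies $|v'-v|\le C|p^0|e^{-\lambda_*t/2}$ and
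\[
\|z'(t)-z(t)\|_\sm\le C|p^0|e^{-\lambda_*t/4}\sup_{t'\ge0}e^{-\lambda_*t'/4}\big(\max_i\sm(\mathsf k_i)+\|z(t')\|_\sm\big).
\]
It depends continuously on $p^0$ and on $v$, for locally uniform convergence in $\ell^1$. The constants $C$ and $\delta_*^{-1}$ are polynomial in $\lambda_*^{-1}$, $\mathfrak r^{-1}$ and $\|\cP\|$.
\end{lemma}
\begin{proof}
In the norm $|\theta|+(|y|+\|z\|_0)/\delta'$, the vector field of $\cP$ has Lipschitz constant $O(\delta'+\delta_*/\delta')$. The linear flow is isometric except on $p,q$. In Duhamel's formula for $v'-v$, integrate $p$ from $0$ and all other components from $+\infty$. For $\delta_*\ll\delta'\ll1$ this is a contraction for each time weight $e^{bt}$ with $\lambda_*/4\le b\le\lambda_*/2$. Comparing two weights gives continuity. By the tame bounds, the contraction preserves the closed set defined by the displayed inequality.
\end{proof}

Let $\cQ\subset\R^m$ be a closed box and $X$ a compact metric space. A continuous map $g:X\to\cQ$ is \emph{essential} if every continuous map $X\to\R^m$ that agrees with $g$ on $g^{-1}(\partial\cQ)$ takes all values in the interior of $\cQ$. The identity of $\cQ$ is essential by Brouwer's theorem.

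\begin{lemma}\label{essential}
Let $g:X\to\cQ$ be essential, $E$ an invertible affine map, and $\cQ'$ a box whose center $c$ is interior to $E\cQ$. Let $f:X\to\R^m$ be continuous. Suppose that on $g^{-1}(\partial\cQ)$ the map $f$ avoids the interior of $\cQ'$ and the segment from $f$ to $Eg$ avoids $c$. Then $f:f^{-1}(\cQ')\to\cQ'$ is essential.
\end{lemma}
\begin{proof}
Otherwise $f$ can be changed, only where it is interior to $\cQ'$, so as to omit $c$. By Borsuk's homotopy extension theorem, the restriction of $Eg$ to $g^{-1}(\partial\cQ)$ then has an extension omitting $c$. This is a contradiction.
\end{proof}

\section{Resonant Frequencies}\label{s3}
Fix exponents
\[
\max(2-a,\tfrac23)<c_1<c_2<c_3<1 ,
\]
and let $\eps>0$ be sufficiently small in terms of $a,c_1,c_2,c_3$.

\subsection{A nonvanishing interaction}
For $x\in\R^r$ and $B\subset\{1,\dots,r\}$, put $x_B=\sum_{i\in B}x_i$ and $\omega_B=\sum_{i\in B}\omega(x_i)$. Set $f_\emptyset=0$ and $g_\emptyset=f_{\{i\}}=1$. For the remaining proper subsets, define
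\begin{equation}\label{trees}
(\omega_B-\omega(x_B))f_B=\sum f_{B_1}g_{B_2}f_{B_3},\qquad
-(\omega_B+\omega(x_B))g_B=\sum g_{B_1}f_{B_2}g_{B_3},
\end{equation}
where the sums run over ordered partitions $B=B_1\sqcup B_2\sqcup B_3$. Let $T(x)$ be the first sum for $B=\{1,\dots,r\}$. Call $x$ \emph{good} if its entries are distinct, $x_B\neq0$ for $B\ne\emptyset$, the full set is the only $B$ with $|B|\ge2$ and $\omega_B=\omega(x_B)$, and $T(x)\ne0$.

\begin{lemma}\label{good}
For each odd $r\ge3$ there is $X_*$ such that for every $X\ge X_*$ there is a good $x$ with $x_1=X$, $\frac12<|x_i|<3$ for $i\ge2$, and $\sum x_i>X$.
\end{lemma}
\begin{proof}
For $r=3$,
\[
T=\sum_{i<j}\frac4{\omega(x_i)+\omega(x_j)-\omega(x_i+x_j)}-\sum_i\frac1{\omega(x_i)} .
\]
Fix $t\in(1,2)$. For large $X$ there is $0<\tau\sim X^{1-a}$ such that $x=(X,t,\tau-t)$ satisfies $\sum\omega(x_i)=\omega(X+\tau)$. The terms of $T$ not involving $X$ add up to $\tau^a/\omega(t)^2+O(\tau^2)$. The two fractions involving $X$ and another entry have denominators of size $X^{a-1}$ whose sum is $O(1)$, so together they are $O(\tau^2)$. Also $1/\omega(X)=O(\tau^2)$. Since $a<2$, we get $T>0$.

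For $r=2l+1$, fix generic $t_1,\dots,t_l\in(1,2)$ and perform $l$ such steps in succession, adding the pairs $(t_i,\tau_i-t_i)$ to $X$. Let $B_i$ consist of $X$ and the first $i$ pairs. For large $X$, the $B_i$ are the only sets with $|B|\ge2$ and $\omega_B=\omega(x_B)$. Indeed:
\begin{itemize}
\item if $B$ omits $X$, then $\omega_B-\omega(x_B)$ has a nonzero limit, by genericity;
\item if $B$ contains $X$ and exactly one member of some pair, this quantity is of size $X^{a-1}$;
\item if $B$ consists of $X$ and full pairs, it is positive by strict convexity unless $B$ is some $B_i$.
\end{itemize}
Now perturb the second member of each pair, so that $\delta_i=\omega_{B_i}-\omega(x_{B_i})$ is small and nonzero for $i<l$, while $\delta_l=0$. In \eqref{trees}, the terms containing all the poles $\delta_i^{-1}$ factorize. Thus $\delta_1\cdots\delta_{l-1}T$ tends to the product of the $l$ positive three-term amplitudes, and $T\neq0$.
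\end{proof}

A \emph{chain} of length $\ell$ and order $r$ has an index set $S$ consisting of $b_0,\dots,b_\ell$ and disjoint groups $G_1,\dots,G_\ell$ of $r-1$ indices each. Put
\[
B_j=G_j\cup\{b_{j-1}\},\qquad v_j=\mathbf 1_{B_j}-e_{b_j}\in\Z^S,\qquad\Lambda=\operatorname{span}_\Z(v_j).
\]
Let $\mathcal R\subset\R^S$ be the set where $v_j\cdot x=v_j\cdot\omega(x)=0$ for all $j$. Applying Lemma \ref{good} repeatedly, for $r\ge5$ we obtain a nonempty relatively open subset of $\mathcal R$ on which every $x|_{B_j}$ is good and
\begin{equation}\label{sizes}
|x_{b_0}|<2X_*,\qquad |x_i|<3\ \ (i\in G_j),\qquad x_{b_\ell}>\ell^{1/a}.
\end{equation}

\subsection{Choice of integers}
We use two classical facts. The first is van der Corput's second and third derivative tests \cite{GrKo}. The second is the theorem of Branton and Sargos \cite{BS}: if $|f''|\sim\mu$ on an interval of length at most $N$, then
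\begin{equation}\label{BS}
\#\{k\in\Z:\operatorname{dist}(f(k),\Z)\le\eta\}\lesssim N\eta+N\mu^{1/3}+(\eta/\mu)^{1/2}+1 .
\end{equation}

\begin{lemma}\label{llt}
There is $r_*=r_*(a,c_3)$ with the following property. Let $k_1,\dots,k_{r_*}$ be independent random integers with weights $\psi_i(k/N)$, where $0\le\psi_i\in C_c^\infty(\R\setminus0)$. Let $F\in C_c^\infty(\R)$. Then, uniformly in $e\in\Z$ and $E\in\R$,
\[
\mathbb E\Big[\mathbf 1_{\sum k_i=e}\,F\big(N^{c_3}(\textstyle\sum\omega(k_i)-E)\big)\Big]=N^{-1-a-c_3}\Big(\mathfrak f(e/N,E/N^a)\int F+o(1)\Big).
\]
Here $\mathfrak f$ is the continuous density of $(\sum x_i,\sum\omega(x_i))$ for independent real $x_i$ with weights $\psi_i$.
\end{lemma}
\begin{proof}
Use Fourier inversion, with $\Sigma_i=\mathbb E\,e^{i\phi k_i+i\tau\omega(k_i)}$ and $|\phi|\le\pi$. Fix a small $\delta>0$. The range $|\tau|\ge N^{c_3+\delta}$ is negligible. For $|\tau|\le N^{\delta-a}$, Poisson summation replaces $\Sigma_i$ by the corresponding integral, which is $O((1+N|\phi|+N^a|\tau|)^{-1/2})$. This range gives the main term. In between, $|\Sigma_i|\le N^{-\delta'}$ for some $\delta'>0$. This follows from the second derivative test if $|\tau|N^{a-2}\le N^{-\delta}$, and otherwise from the third derivative test, since $a+c_3<3$. Take $r_*>10/\delta'$.
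\end{proof}

\begin{lemma}\label{integers}
Let $L\ge1$, let $r\ge20Lr_*$ be odd, and fix $\ell$ and $e_*\in\Z$. There is a point $x^0$ in the open set above, and an arbitrarily small neighborhood of it, such that the following holds for large $N$. Let $\varpi_1,\dots,\varpi_\ell$ be bounded, and let $\cO\subset\Z\times\R$ have at most $N^\eps$ elements, all of size at most $N^\eps$. Then there is $k\in\Z^S$, with $k/N$ in the neighborhood, such that:
\begin{itemize}
\item[(i)] $v_j\cdot k+e_*=0$ and $|v_j\cdot\omega(k)+\varpi_j|\le N^{-c_3}$ for all $j$.
\item[(ii)] If $m\notin\Lambda$ and $|m|_1\le Lr$, then $|m\cdot k|\gtrsim N$ and $|m\cdot\omega(k)|\gtrsim N^a$.
\item[(iii)] For such $m$, let $|e|\le N^\eps$, and take one or two integers $j_\nu$, not among the $k_i$, with signs $\varsigma_\nu$ such that $m\cdot k+\sum\varsigma_\nu j_\nu+e=0$. Put $\Delta=m\cdot\omega(k)+\sum\varsigma_\nu\omega(j_\nu)$. Then $|\Delta|\ge N^{2\eps}$, unless there are two $j_\nu$ and $m\in pe_i+\Lambda$ with $|p|\ge2$.
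\item[(iv)] Suppose that $m=pe_i$ with $2\le|p|\le2Lr$, that there are two $j_\nu$, and that $|\Delta|\le2N^{2\eps}$. Then $|j_\nu|\sim N$. Moreover $|\Delta+\varpi|\ge N^{-c_1}$ whenever $(e,\varpi)\in\cO$, provided that $\varsigma_1=\varsigma_2$ or $|\varpi|\ge N^{-\eps}$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Removing the constraints.} Call a union of subsets $A_j\subset G_j$ of size $r_*$ an \emph{absorbing set}. The entries in $G_j$ are distinct, so the equations of $\mathcal R$ can be solved for coordinates in any absorbing set. The other coordinates then range over an open set.

Choose the $k_i$ independently, with smooth weights concentrated near $Nx_i^0$. Let $W$ be the product over $j$ of the cutoffs in Lemma \ref{llt} expressing (i), with $F\ge0$ supported in $[-1,1]$. Conditionally on the coordinates outside an absorbing set, $W$ has mean $O(N^{-\ell(1+a+c_3)})$. Its total mean is at least of this order, since the limiting densities are positive at $x^0$. So it suffices to show that (iii) and (iv) fail only on finitely many events, each of probability $o(1)$ and each independent of some absorbing set.

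If $|m|_1\le Lr$, then at least $r/2$ indices in each $G_j$ have $|m_i|\le3L$. Hence $m$ is constant on some $A_j$. Subtracting an element of $\Lambda$ changes $e$ and $\Delta$ by $O(1)$ under (i). We may therefore assume that $m\ne0$ vanishes on an absorbing set, and treat the remaining coordinates as free. We choose $x^0$ generically with respect to the finitely many conditions below, which gives (ii).

Note that $a$-th powers of pairwise nonproportional linear forms are linearly independent on every open set where the forms do not vanish. To see this, restrict to a generic line and compare branch points.

\emph{One integer $j_1$.} We have $m\cdot\omega(x^0)\ne\pm\omega(m\cdot x^0)$ unless $m=\pm e_i$. In that case $j_1\ne k_i$ gives $|\Delta|\gtrsim N^{a-1}$.

\emph{Two integers.} Consider $m\cdot\omega(x)+\varsigma_1\omega(t_1)+\varsigma_2\omega(t_2)$, where $m\cdot x+\varsigma_1t_1+\varsigma_2t_2=0$. As a function of $t_1$ it is proper, and strictly monotone, convex or concave. Away from its zeros, $|\Delta|\gtrsim N^a$. A zero with $t_1t_2=0$ forces $m\cdot\omega(x)=\pm\omega(m\cdot x)$, and a double zero forces $m\cdot\omega(x)=\pm2\omega(m\cdot x/2)$. At $x^0$ these occur only for $m=\pm e_i$ and $m=\pm2e_i$ respectively.

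For $m=\pm e_i$, all zeros have $t_1t_2=0$. Near them, one integer is $k_i+e'$ with $e'\ne0$, and the other is $O(|e'|+N^\eps)$. So $|\Delta|\gtrsim|e'|N^{a-1}$.

Suppose next that $m$ has at least two nonzero entries. Each zero is analytic and homogeneous in $x$. The bound $|\Delta|\lesssim N^{2\eps}$ forces $j_1$ to lie within $O(N^{2\eps+1-a})$ of an analytic function of $(k,e)$ that is homogeneous of degree one. If $t_1(x)$ is not linear, this function has second derivative of size $1/N$ in some integer direction. Then \eqref{BS} bounds the probability by $N^{-\delta}$, with $\delta=\delta(a)>0$, and we may sum over $e$.

If $t_1(x)$ is linear, linear independence and the linear relation force $m=\pm e_i\pm e_{i'}$ and $\{t_1,t_2\}=\{x_i,x_{i'}\}$. The two integers are then $k_i+e_1$ and $k_{i'}+e_2$, with $0<|e_\nu|\lesssim N^\eps$. We get $|e_1\omega'(k_i)\pm e_2\omega'(k_{i'})|\lesssim N^{2\eps}$, which has probability $O(N^{1-a+2\eps})$. This proves (iii).

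\emph{Proof of} (iv). Write $k$ for $k_i$. All zeros have $t_1t_2\neq0$, so $|j_\nu|\sim N$. If $\varsigma_1\ne\varsigma_2$, the zero is simple. The solution $j_1$ of $\Delta+\varpi=0$ is $k\Theta(e/k,\varpi|k|^{-a})$, with $\Theta$ analytic and $\partial_2\Theta\ne0$. Its second derivative in $k$ has size $|\varpi|N^{-1-a}$. By \eqref{BS} with $\eta\sim N^{1-a-c_1}$, there are $O(N^{1-c_1/2+\eps})$ bad values of $k$.

If $\varsigma_1=\varsigma_2$, zeros exist only for $|p|=2$. Then
\[
\pm\Delta=\omega(k+e_1)+\omega(k+e_2)-2\omega(k),\qquad e_1+e_2=\pm e,\qquad e_1e_2\ne0,
\]
and $|\Delta|\le2N^{2\eps}$ forces $|e_\nu|\le N^{1/2+\eps}$. On that set, Taylor expansion shows that $\partial_k\Delta$ has constant sign and size $(e_1^2+e_2^2)N^{a-3}$. (When $e\neq0$, use that the first and second order terms of $\Delta$ nearly cancel and have different homogeneity in $k$.) Summing over $e_1$, there are $O(N^{1/2+\eps}+N^{3-a-c_1})$ bad values of $k$. As $c_1>2-a$, in both cases we may sum over $\cO$.
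\end{proof}

\section{Normal Forms}\label{s4}
\subsection{Parameters}\label{param}
Fix $L=10^4$ and a large odd $r=r(a)\ge20Lr_*$. Put $s_0=2r$ and let $s\ge s_0$. Then choose, in this order, a large $L_0$, a large odd $r_0\ge20L_0r_*+100/\eps$, and a large $K$. All of these depend only on $a$ and $s$.

Now fix a chart, called the \emph{old} chart, and let $U=\cU(\theta,0,0)$. Choose $n_*$ such that $e^{-in_*\cdot\theta}$ occurs in $\bar U^{r-1}$; its charge shows that $n_*\ne0$. Choose $n_0$ such that $e^{-in_0\cdot\theta}$ occurs in $\bar U^{r_0-1}$ and $n_0\cdot An_*\ne0$. This is possible, since otherwise $U$ would be constant in the direction $An_*$, whereas the chart is an immersion. Put
\[
C_{00}=n_0\cdot An_0-r_0-1<0,\qquad\kappa=n_0\cdot An_*/C_{00}\neq0,\qquad Q(t)=4\arctan e^t .
\]
The function
\[
\mathcal M(b)=\int_\R\dot Q(t)\,e^{i(bt+\kappa Q(t))}\,dt
\]
is analytic and not identically zero.

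Fix $\ell\ge2$ and small $\delta_1,\delta_2>0$, to be specified in \S\ref{s5}. Choose $\beta\in\R^\ell$ with rationally independent entries and $\mathcal M(\pm\beta_j)\neq0$, and choose $\mathbf d\perp\beta$ with $|d_j-1|\le\delta_1/4$. From now on, constants may depend on all these choices, and $o(1)$ refers to a parameter $N_0\to\infty$.

Let $S_0$ be a chain of length one and order $r_0$ at scale $N_0$. It is given by Lemma \ref{integers} with $L_0$ in place of $L$, with $e_*$ the momentum of $e^{-in_0\cdot\theta}$, and with $\varpi_1=n_0\cdot\xi$. For $\cO$ take the momenta and frequencies of the harmonics $|n|\le2\log^2N_0$. Put $I_0=N_0^{-4sr_0}$.

In \S\ref{pend} we obtain from $S_0$ alone a number $\lambda$ with
\[
\lambda^2\sim N_0^{-a(r_0-2)}I_0^{(r_0+1)/2},
\]
and frequencies $\xi^*$ for the angles $\theta$ and the modes of $S_0$, within $O(N_0^{-c_3})$ of the old ones. Given these, set
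\[
N=\lambda^{-1/c_2},\qquad I=\delta_2^2N^{-2s},\qquad\eta=I^{100r},\qquad\mu=N^{-a(r-2)}I^{(r-1)/2}/\lambda .
\]
Then $\log N\sim\log N_0$, $I_0^{-1}\le N^{\eps/20}$ and $I^r\le\mu\le I^{r/2-1}$.

Let $S_1$ be a chain of length $\ell$ and order $r$ at scale $N$. It is given by Lemma \ref{integers} with $e_*$ the momentum of $e^{-in_*\cdot\theta}$ and $\varpi_j=n_*\cdot\xi^*-\lambda\beta_j$. For $\cO$ take the momenta and $\xi^*$-frequencies of the harmonics of order at most $2\log^2N_0$ in $\theta$ and $L_0r_0$ in $S_0$.

We identify the chains with their sets of frequencies. Write $w_k=z_k$ for $k\in S_0\cup S_1$, and $\zeta$ for all other normal variables. Let $\cA=(y,|w_k|^2)$, with conjugate angles $\vartheta$, so that $w_k=|w_k|e^{-i\vartheta_k}$. Let $V_0=(n_0,v_0)$ come from $S_0$, and $V_j=(n_*,v_j)$, $1\le j\le\ell$, from $S_1$. Put $\varphi_j=V_j\cdot\vartheta$.

A monomial is \emph{resonant} if its harmonic in $\vartheta$ lies in the span of the $V_j$ and its $\zeta$-part is $1$, $|\zeta_j|^2$ or $p_iq_i$. It is \emph{negligible} if $|n|>\log^2N_0$, or its degree in $(y,w)$ exceeds $K$, or its degree in $S_0$ exceeds $L_0r_0$, or its degree in $S_1$ exceeds $Lr$. We will work where $|y|\lesssim N_0^{-c_3}$, $|w_k|\le I_0^{1/3}$ on $S_0$, and $|w_k|\lesssim I^{2/5}$ on $S_1$. There, negligible monomials contribute $O(\eta)$, and this remains true if the thresholds are halved.

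We first record the size of high normal frequencies. Let $\mathsf D$ and $\mathsf F$ multiply a harmonic by its momentum and its frequency.

\begin{lemma}\label{wkb}
Let $U,\Psi,\Psi'$ be uniformly bounded analytic functions on a torus, on whose harmonics $|\mathsf D|+|\mathsf F|\le|k|^\eps$, up to rapidly decaying tails. Let $V$ be the part of $2|U|^2$ with nonzero momentum. Suppose that $\Psi=1+o(1)$, $\Omega=\omega(k)+O(1)$ and, up to $O(|k|^{-1})$,
\begin{equation}\label{lin}
\begin{aligned}
(\Omega+\mathsf F)\Psi&=(\omega(k+\mathsf D)+V)\Psi+U^2\Psi',\\
-(\Omega+\mathsf F)\Psi'&=(\omega(k+\mathsf D)+V)\Psi'+\bar U^2\Psi .
\end{aligned}
\end{equation}
Then $\Omega=\omega(k)+O(|k|^{-c_3})$.
\end{lemma}
\begin{proof}
The second equation gives $\Psi'=O(|k|^{-a})$. The first shows that the harmonics of $\Psi$ with $\mathsf D\ne0$ are $O(|k|^{1-a})$. Hence, with the derivation $\mathsf X=\mathsf F-\omega'(k)\mathsf D$,
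\[
(\Omega-\omega(k))\Psi+\mathsf X\Psi=V\Psi+O(|k|^{-1+2\eps}).
\]
Since $V$ has no harmonics of zero momentum, we can solve $\mathsf X\phi=V$, up to the tails, with $\phi=o(1)$. Multiply by $e^{-\phi}$ and average.
\end{proof}

System \eqref{lin} is the linearization of \eqref{pde}; the variation of $M$ is rapidly decaying in $k$. It holds for the coefficients of $z_k$ in $\cU$ and $\bar\cU$ on the old torus. So $\Omega_k=\omega(k)+O(|k|^{-c_3})$, and each $e^{-i\varphi_j}$ has divisor $O(N_0^{-c_3})$.

\subsection{Birkhoff normal form}
The next two lemmas are applied first with $S_0$ alone, the future modes of $S_1$ being part of $\zeta$, and then once more with both chains. Call a monomial \emph{exceptional} if it falls under the exception in Lemma \ref{integers}(iii) and its divisor is smaller than $\frac12N^{2\eps}$. Here we use $S_1$ if its harmonic in $S_1$ is outside the lattice of $S_1$. Otherwise we use $S_0$, with $N_0$ in place of $N$.

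\begin{lemma}\label{birk}
There is a symplectic transformation, with uniformly bounded generators of degree at least $3$ on a fixed domain, after which
\[
\cH=Z(\theta,y,w)+\mathcal D+\mathcal E+O(\zeta^3)+\text{negligible terms}.
\]
Here $Z$ is resonant, $\mathcal D$ is resonant and quadratic in $\zeta$, and $\mathcal E$ consists of exceptional monomials. Moreover:
\begin{itemize}
\item[(a)] The part $Z_0(\cA)$ of $Z$ independent of the angles has Hessian $A\oplus(-\mathrm{Id})+o(1)$ at $0$.
\item[(b)] The coefficients of $|w_k|^2|\zeta_j|^2$ and $|w_k|^2p_iq_i$ are $o(1)$, uniformly in $j$.
\item[(c)] For $|k|\sim N_0$, the coefficient of $z_k$ in $\cU$ is $1+o(1)$ as a function of $Y=(\theta,y)$. For $|k|\sim N$, the same holds as a function of $Y=(\theta,y,w|_{S_0})$.
\end{itemize}
The second application does not change $Z$ on $\{w|_{S_1}=0\}$.
\end{lemma}
\begin{proof}
In increasing order of degree, remove all monomials at most quadratic in $\zeta$ that are not resonant, exceptional or negligible. Their divisors are of three kinds.

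If the harmonic in $S_1$ is outside its lattice, the divisor is at least $\frac12N^{2\eps}$. This follows from Lemma \ref{integers}(iii), while (ii) excludes invariant monomials with no elliptic $\zeta$. Hyperbolic factors change only the imaginary part. Otherwise we subtract multiples of $V_1,\dots,V_\ell$, and the same argument for $S_0$ gives $\frac12N_0^{2\eps}$ if the harmonic in $S_0$ is outside its lattice. In the remaining case, subtracting also a multiple of $V_0$ leaves an old divisor, up to $O(N_0^{-c_3})$. As $|n|\le\log^2N_0$, (H2) bounds it below by a constant times $\langle n\rangle^{-\tau}$.

The generators are therefore uniformly bounded, and \eqref{bracket} applies to finitely many steps.

The monomials of the generators that affect (a)--(c) and contain the relevant variable $z_k$ either have a divisor tending to infinity or contain $|z_k|^2$. In both cases they are $o(1)$, by (H3) and induction on the degree, as in Lemma \ref{H3}. So the coefficients in (a)--(c) are the old ones up to $o(1)$. The $y^2$ term is unchanged because there are no terms $y_iz_\nu$. Now (H1) and (H3) give (a)--(c).

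Finally, all generators in the second application are at least quadratic in $(w|_{S_1},\zeta)$, which gives the last claim.
\end{proof}

\begin{lemma}\label{coupling}
After a further transformation of the same kind, the terms of $Z$ of lowest degree in $S_1$ that depend on $\varphi_1,\dots,\varphi_\ell$ are
\[
N^{-a(r-2)}\sum_j\Big(G_j(Y)\,\bar w_{b_j}\prod_{k\in B_j}w_k+\text{c.c.}\Big).
\]
The $G_j$ have bounded coefficients, and $|G_j|\sim1$ at $y=0$, $w=0$. The same holds for $S_0$ and $\varphi_0$, with $N_0,r_0$ in place of $N,r$.
\end{lemma}
\begin{proof}
We treat one link of $S_1$, and read all identities coefficientwise in $Y$, modulo negligible monomials. On $\zeta=0$, \eqref{pde} reads
\[
i\{\cU,Z\}=\omega(D)\cU+(|\cU|^2-2M)\cU .
\]
For $B\subset B_j$, let $\cU_B(Y)$ and $\cU_B'(Y)$ be the coefficients of $w^B=\prod_{k\in B}w_k$ in $\cU$ and $\bar\cU$. Let $\cL$ be the derivative along the flow of $Z$ on $\{w|_{S_1}=0\}$, and let $\Omega_k(Y)$ be the coefficient of $|w_k|^2$ in $Z$. Put $x=k/N$.

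For proper $B$, the linear operators acting on $\cU_B$ and $\cU'_B$ are $N^a(\omega_B\mp\omega(x_B))+O(N^{a-1+\eps})$. By Lemma \ref{birk}(c) and induction on $|B|\ge1$,
\[
\cU_B=N^{-a(|B|-1)}\big(f_B\,\bar\cU_\emptyset^{\,|B|-1}+o(1)\big),\qquad
\cU'_B=N^{-a|B|}\big(g_B\,\bar\cU_\emptyset^{\,|B|+1}+o(1)\big).
\]
Indeed, the products of leading size are exactly those in \eqref{trees}. Those with an unconjugated factor $\cU_\emptyset$ are smaller by $N^{-a}$, and $M$ does not contribute because $x_B\neq0$.

For $B=B_j$, let $G(Y)$ be the coefficient of $w^B\bar w_{b_j}$ in $Z$. Let $(\Psi,\Psi')$ be the coefficients of $w_{b_j}$ in $(\cU,\bar\cU)$; they solve the linearized equation. The pair $(\cU_B,\cU_B')$ solves it with the additional term $G\cdot(\Psi,\Psi')$ and with the sources
\[
\mathcal S=N^{-a(r-2)}\big(T(x)\bar\cU_\emptyset^{\,r-1}+o(1)\big),\qquad\mathcal S'=O(N^{-a(r-1)}).
\]
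Write $\langle\cdot\rangle$ for the spatial mean, with the momenta of the $w_k$ taken into account. Since the coordinates are symplectic, $\langle|\Psi|^2-|\Psi'|^2\rangle=1$. Put $\mathfrak c=\langle\cU_B\bar\Psi-\cU_B'\bar\Psi'\rangle$. In the derivative of this pairing, all terms of the linearized operator cancel, leaving
\[
G+\Big(i\cL+\sum_{k\in B}\Omega_k-\Omega_{b_j}\Big)\mathfrak c=\langle\mathcal S\bar\Psi+\mathcal S'\bar\Psi'\rangle .
\]
Take the resonant part of this identity. The Lie transform generated by the resonant part of $i\mathfrak c\,w^B\bar w_{b_j}+\text{c.c.}$ replaces $G$ by the resonant part of the right side. At $y=0$, $w=0$, this is $N^{-a(r-2)}e^{-in_*\cdot\theta}$ times a number that equals, up to $o(1)$, the product of $T(x)$ and the chosen Fourier coefficient of $\bar U^{r-1}$. Both factors are bounded away from zero.

The generator is bounded, resonant, independent of $\zeta$, and of degree $r+1$ in $S_1$. So Lemma \ref{birk} remains valid. The proof for $S_0$ is the same.
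\end{proof}

\subsection{The pendulum}\label{pend}
Define $\cA^*$ by giving each mode of $S_0$ the action $I_0$, each mode of $S_1$ the action $0$, and taking $y$ parallel to $n_0$ so that $V_0\cdot\nabla Z_0(\cA^*)=0$. By Lemma \ref{birk}(a), this determines $y=O(N_0^{-c_3})$. Put $\xi^*=\nabla Z_0(\cA^*)$.

By Lemma \ref{coupling}, near $\cA^*$ the $\varphi_0$-dependent part of $Z$ is $\eps_0(\cos(\varphi_0-\psi_0)+o(1))$, where $\eps_0\sim N_0^{-a(r_0-2)}I_0^{(r_0+1)/2}$. Terms of higher degree are smaller, because $I_0\ll N_0^{-ar_0}$. We set $\lambda^2=|C_{00}|\eps_0$. This, and the components of $\xi^*$ outside $S_1$, depend only on $S_0$, as required in \S\ref{param}.

At $\cA^*$, the pendulum term perturbs the linear flow on the torus by $O(\lambda^2/I_0)=O(N^{-1})$. So Lemma \ref{wkb} gives $\xi_k^*=\omega(k)+O(N^{-c_3})$ for $k\in S_1$. Therefore
\begin{equation}\label{detune}
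V_j\cdot\xi^*=\lambda(\beta_j+o(1)),\qquad1\le j\le\ell .
\end{equation}

Let $\mathbf I^{\rm f}\in\R^{S_1}$ equal $1+\delta_1$ at $b_\ell$ and $\delta_1$ elsewhere. All entries on the segment
\[
\mathbf I^{\rm f}+t\sum d_jv_j,\qquad 0\le t\le1,
\]
are at least $\delta_1/2$. At $t=1$ they are at most $2$, and those at $b_1,\dots,b_\ell$ are at most $2\delta_1$.

Let $\mathfrak D$ be the following domain. The actions of $S_1$ lie in a small complex neighborhood, of radius $\sim I$, of $I$ times this segment. The other actions lie within $\lambda N^\eps$ of $\cA^*$. The normal radius is $\varrho=I$.

\begin{lemma}\label{reduce}
After a symplectic transformation that fixes $\{\zeta=0\}$, on $\mathfrak D$ we have
\begin{equation}\label{global}
\cH=Z+\mathcal D+O(\zeta^3)+O(\eta),
\end{equation}
with $\mathcal D$ resonant. Uniformly in the index, each coefficient of $\mathcal D$ is the sum of three terms:
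\begin{itemize}
\item a polynomial in $\cA$, equal to the old frequency up to $o(1)$, with derivatives $O(1)$ in $y$ and $o(1)$ in the other actions;
\item a $\varphi_0$-dependent term of size $O(\lambda^2N^\eps)$, polynomial in $(y,w,\bar w)$;
\item a term of size $O(I^{3/2})$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Step 1.} Continue the procedure of Lemma \ref{birk} for the nonresonant terms that are quadratic in $\zeta$ and independent of $S_1$, now including the exceptional ones. Their divisors are $\gtrsim N_0^{-c_1}$, by Lemmas \ref{integers}(iv) and \ref{wkb}. The proviso in (iv) holds: if $\varsigma_1\ne\varsigma_2$, the old harmonic has nonzero charge, so it is nonzero and (H2) applies.

By induction, a monomial of the generator with $l$ factors $y,w$ has coefficient $O(N_0^{c_1l})$. This is harmless, since $|y|\lesssim N_0^{-c_3}$ and $|w|\ll N_0^{-1}$. The generators are at least quadratic in $w$, so the terms of $\mathcal D$ linear in the actions do not change. Together with Lemma \ref{birk}(b), this gives the first two terms in the statement.

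Let $\Omega^*$ be the value of the polynomial part at $\cA^*$. By Lemma \ref{wkb}, $\Omega_j^*=\omega(j)+O(N^{-c_3})$ for $|j|\sim N$.

\emph{Step 2.} The remaining nonresonant terms quadratic in $\zeta$ are at least quadratic in $w|_{S_1}$. Use action-angle variables on $\mathfrak D$, with strip widths given by $e^{\rho}=N^{\eps/r_0}$ on $S_0$ and $e^\rho=I^{-1/10}$ on $S_1$. The kernels of these terms are then $O(I^{4/5})$. After halving the strips, harmonics beyond the thresholds of \S\ref{param} contribute $O(\eta)$.

Within the thresholds, all nonresonant divisors formed with $(\xi^*,\Omega^*)$ are $\gtrsim N^{-c_1}$. The only new case is Lemma \ref{integers}(iv) for $S_1$. If $\varsigma_1\ne\varsigma_2$, the harmonic in $(\theta,S_0)$ has nonzero charge. Its frequency is then at least $N^{-\eps}$, by Lemma \ref{integers}(ii) for $S_0$ or by (H2), so the proviso holds.

On $\mathfrak D$, the vector field of $Z-\xi^*\cdot\cA$, measured relative to the radii, is $O(\lambda N^{3\eps})$. So is the difference between the coefficients of $\mathcal D$ and $\Omega^*$. Solving the homological equation with the constant frequencies $(\xi^*,\Omega^*)$ therefore reduces the nonresonant terms by the factor
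\[
N^{c_1}\big(\lambda N^{3\eps}+I^{4/5}\big)\lesssim N^{-\eps}.
\]
A bounded number of steps reduces them to $O(\eta)$. The bracket of a nonresonant term with a resonant one is nonresonant. So $\mathcal D$ changes only by $O(I^{8/5}N^{c_1})=O(I^{3/2})$.
\end{proof}

Replace the angle of the last mode of $S_0$ by $\varphi_0$, and write $\cA=\cA'+PV_0$. Let $Z^\circ$ be the part of $Z$ independent of $\varphi_1,\dots,\varphi_\ell$. Measure $P$ in units of $\lambda$, and time in units of $1/\lambda$. By Lemma \ref{birk}(a) and \eqref{detune}, for $\cA'=\cA^*+O(I)$ the flow of $Z^\circ$ converges to that of a pendulum with a saddle of exponent $1$. Along a separatrix, up to constants and reversal of time,
\begin{equation}\label{limit}
\varphi_0=Q(t),\qquad\varphi_j=\beta_jt+\kappa Q(t).
\end{equation}
By Lemma \ref{coupling} and $s\ge2r$, we have $Z-Z^\circ=O(\mu\lambda I)$. Its leading part is a sum of terms $\cos(\varphi_j+\psi_j)$, with amplitudes of exactly this order.

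\begin{lemma}\label{saddle}
In a neighborhood of the saddle of fixed size in these units, there are analytic coordinates $(p,q)$, with area form $\lambda\,dp\wedge dq$, and new action-angle variables, in which
\begin{equation}\label{local}
\cH=h(\cA')+\lambda^2F(pq,\cA')+\mathcal D+O(\zeta^3)+O(\eta).
\end{equation}
Here $F(0,\cdot)=0$, $\partial_1F(0,\cdot)=1+o(1)$, and $\mathcal D$ is diagonal and independent of the angles. The Hessian of $h$ converges to a negative definite matrix. The actions change by $O(\mu I)$, and only in the span of $V_1,\dots,V_\ell$.
\end{lemma}
\begin{proof}
For $Z^\circ$ this is Moser's normal form \cite{Mos}: near a nondegenerate saddle, an analytic Hamiltonian with one degree of freedom is a function of $pq$ in suitable analytic symplectic coordinates, which depend analytically on parameters. The parameters here are the actions $\cA'$, whose conjugate angles are shifted accordingly. The function $h$ is the critical value of $Z^\circ$. Its Hessian is thus, up to $o(1)$, the Schur complement of $A\oplus(-\mathrm{Id})$ with respect to $V_0$, which is negative definite.

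Next remove the terms $e^{im\cdot\varphi}p^lq^{l'}$ with $m\in\Z^\ell\setminus0$. Their divisors, as functions of $(pq,\cA')$, are close to $\lambda(m\cdot\beta\pm i(l-l'))$. For bounded $m$ they are $\gtrsim\lambda$ on a small fixed neighborhood. Each step gains a factor $O(\mu)$, so a bounded number of steps, involving only bounded $m$, leaves $O(\eta)$. The function $h$ changes by $O(\mu^2\lambda I)$, which does not affect the limit of its Hessian.

The angle-dependent coefficients of $\mathcal D$ are $O(I^{3/2})\ll\lambda$. They are removed by a diagonal generator with the same divisors.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}
The proof has three steps. We construct a new torus at the saddle, follow its stable manifold backwards along the chain, and join the resulting orbit to the previous solution.

\subsection{The new torus}
\begin{lemma}\label{kam}
For large $N_0$ there is a new chart, whose coordinates differ from those of Lemma \ref{saddle} by $O(I^{90r})$, apart from a translation of the actions and a rescaling of $p,q$. On its torus, the actions of $S_1$ are $I(\mathbf I^{\rm f}+o(1))$. Its hyperbolic variables are the old ones and one new pair, with exponent $\lambda(1+o(1))$.
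\end{lemma}
\begin{proof}
Let $\cA'$ range over a ball of radius $I/\log N$ about the point at which $S_1$ has actions $I\mathbf I^{\rm f}$ and the other actions are those of $\cA^*$. Expand \eqref{local} about each such point, and use $\xi'=\nabla h$ as a parameter. The strip widths are independent of $N$, and the radii are $\sim I$.

Call \emph{low} the monomials whose part in $(y,z)$ is $1$, $z$, $y$, $zz$ or $yz$. Apart from $\mathcal N$, the low part of $\cH$ is $O(\eta)$. Put $\gamma=I^2$, and fix a large $\tau$.

At step $j$, discard the parameters at which (H2) fails for the current frequencies with constant $2^{-j}\gamma$. Then find a low generator $\chi$ such that the low part of
\[
\{\mathcal N+\cP^{\rm high},\chi\}+\cP^{\rm low}
\]
is a constant plus a correction to $\mathcal N$. Since $\cP^{\rm high}$ has degree at least $3$, this system is triangular in the degree. It is solved by four divisions. Shrink the domains by relative amounts $2^{-j-3}$, and include Lipschitz seminorms in $\xi'$ in the norms. By \eqref{bracket}, the size $\eta_j$ of the low part satisfies
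\[
\eta_{j+1}\le C^{j+1}I^{-C_1}\eta_j^2,
\]
where $C_1$ is an absolute constant. For $r$ large the scheme converges. The coordinates, the frequencies and their Lipschitz constants change by $O(I^{90r})$. At the end, discard once more the parameters at which (H2) fails with constant $\gamma$.

It remains to see that some parameter survives. Divisors with nonzero imaginary part are at least $\lambda/2$. For the others, write $n=(n^{\rm old},n^{\rm new})$. By Lemmas \ref{birk}(a) and \ref{reduce}, the normal frequencies have derivatives $O(1)$ in the old components of $\xi'$, and $o(1)$ in the new ones. So if $n^{\rm new}\ne0$, or if $|n^{\rm old}|$ exceeds a constant, the divisor changes at a rate at least $\frac12$ along some coordinate direction. The same holds for the Lipschitz perturbations arising in the iteration. Every other divisor is within $o(1)$ of an old one with bounded $n$, and is not small.

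For each $n$, momentum conservation and $a>1$ show that only $O((N^a\langle n\rangle)^{1/(a-1)})$ divisors can be smaller than $1$. The discarded parameters thus have relative measure $O(\gamma I^{-1}N^{a/(a-1)}\log N)=o(1)$.

Now (H1) follows from Lemma \ref{saddle}, (H2) holds by construction, and (H3) follows from Lemma \ref{H3}.
\end{proof}

\subsection{Diffusion}
\begin{lemma}\label{diffusion}
For large $N_0$ there is a solution $v(t)$, $t\ge0$, attracted by the new chart, with the following properties in the coordinates of \eqref{global}. It stays in $\mathfrak D$, with $\|\zeta\|_s\le I^{25r}$. For $0\le t\le N$, the actions of $S_1$ are $I(\mathbf I^{\rm f}+\sum d_jv_j+o(1))$.
\end{lemma}
\begin{proof}
We solve backwards. Thus we reverse time, so that $p$ and the old $p_i$ are expanding, and we measure time in units of $1/\lambda$.

\emph{The family.} Choose base points on the new torus, depending affinely on $\phi\in\R^\ell$, with $(\varphi_1,\dots,\varphi_\ell)=\phi$. Apply Lemma \ref{fiber} in the new chart. Give the new stable coordinate the value $I^{40r}$, and the old ones the values $I^{40r}\pi_i$, where $\pi$ lies in the cube $[-1,1]^{d'}$ and $d'$ is the number of old pairs. We get a continuous family of points attracted by the new chart. They lie within $I^{38r}$ of the torus, also in the norm $\|\cdot\|_s$.

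Modify the equations by truncating each old $p_i$ at the level $I^{30r}$, everywhere except in the diagonal term of its own equation. The diagonal terms preserve $|\zeta_j|$ and contract the old $q_i$. By \eqref{global} and \eqref{tame}, all other terms in the $\zeta$ equations are $O(I^{55r})$. Hence the following holds for times up to $I^{-4r}$, while the actions stay in $\mathfrak D$. The elliptic variables and the old $q_i$ remain $O(I^{35r})$ in $\|\cdot\|_s$. The variables $(\vartheta,\cA)$ follow the vector field of $Z$ up to $O(I^{50r})$. If $\pi_i=\pm1$, then $p_i$ keeps this sign.

The field of $Z$ moves the actions only along the $V_j$. Up to errors $O(I^{30r})$, which play no role below, we may therefore write $\cA'$ as its value on the torus plus $I\sum_{j\ge1}\sigma_jV_j$, and regard $Z$ as constant. Write $h(\sigma)$ for the resulting function. Then $\beta(\sigma)=\nabla h(\sigma)/(\lambda I)$ satisfies
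\[
\beta(\sigma)=\beta+o(1),\qquad\nabla\beta(\sigma)=(I/\lambda)(\mathsf C+o(1)),
\]
with $\mathsf C$ negative definite.

\emph{Passages and excursions.} Fix a small block $|p|,|q|\le\delta_3$ in the coordinates of Lemma \ref{saddle}. Inside it, $\sigma$ and $pq$ are constant up to the errors above,
\begin{equation}\label{energy}
h(\sigma)+\lambda^2F(pq,\cA')=h(0),
\end{equation}
and $\varphi=(\varphi_1,\dots,\varphi_\ell)$ moves with velocity $-\beta(\sigma)+O(|pq|)$.

An orbit that leaves through $p=\delta_3$ with $q=o(1)$ follows a separatrix. After a bounded time it reenters through a side $|q|=\delta_3$. The resulting change in $\sigma$ is
\begin{equation}\label{kick}
\sigma_j'-\sigma_j=\mu\big(\Gamma_j(\sigma)\sin(\varphi_j+\psi_j')+o(1)\big),\qquad\Gamma_j\sim1 .
\end{equation}
Here $\varphi$ is the exit phase, the $\psi_j'$ are constants, and the $\Gamma_j$ have bounded derivatives.

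To see this, note that in the coordinates of \eqref{global}, $\dot\sigma_j/\mu$ is a multiple of $\sin(\varphi_j+\psi_j)$, up to $o(1)$. We integrate it along \eqref{limit}. The first generator in Lemma \ref{saddle} supplies the two tails of the integral over $\R$, taken in the Abel sense. Integration by parts gives
\[
\int_\R e^{i(\beta_jt+\kappa Q(t))}\,dt=-\frac{\kappa}{\beta_j}\mathcal M(\beta_j)\ne0 .
\]

The level set $\{h=h(0)\}$ converges to $\beta^\perp$. On it choose points $\sigma^0=0,\sigma^1,\dots,\sigma^J$, with $J=O(1/\mu)$, that follow the segment $[0,\mathbf d]$ within $o(1)$. We make consecutive points so close that there are phases $\varphi^i$ with
\[
\sigma_j^{i+1}-\sigma_j^i=\mu\Gamma_j(\sigma^i)\sin(\varphi_j^i+\psi_j'),\qquad|\sin(\varphi_j^i+\psi_j')|\le\tfrac12 .
\]
The last phase $\varphi^J$ is arbitrary.

\emph{Induction.} Fix a small $\delta_4$ and then a large $W$, and put $t_*=W\lambda/(\mu I)$. We construct nested compact parameter sets $X_i$, $0\le i\le J$, with the following properties. For parameters in $X_i$, the $(i+1)$-st exit from the block is through $p=\delta_3$, at a time depending continuously on the parameter, and at that time $|\sigma-\sigma^i|\le\ell\mu\delta_4^2$. Moreover, for a suitable lift of the exit phase, the map
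\[
\big((\varphi-\varphi^i)/\delta_4,\ \pi\big):X_i\to[-1,1]^{\ell+d'}
\]
is essential.

At the first exit, $\varphi=\phi+\text{const}+O(1)$. Let $\phi$ range over a large cube. Lemma \ref{essential} then gives $X_0$.

Suppose that $X_i$ is constructed. By \eqref{kick}, at reentry
\[
\sigma'-\sigma^{i+1}=\mu\big(E(\varphi-\varphi^i)+O(\delta_4^2)\big),
\]
where $E$ is diagonal with entries of size $\sim1$. Let $(\mathfrak s,\mathfrak s_\ell)$ be the coordinates of $(\sigma'-\sigma^{i+1})/(\mu\delta_4^2)$ in an orthonormal frame whose last vector is parallel to $\beta$. For small $\delta_4$, Lemma \ref{essential} shows that $(\mathfrak s,\mathfrak s_\ell,\pi)$ is essential on the subset where it lies in the unit cube.

On the faces $\mathfrak s_\ell=\pm1$, \eqref{energy} shows that $|pq|\gtrsim\mu I/\lambda$, with opposite signs on the two faces. These orbits therefore leave the block within time $O(\log N)$, through opposite sides $p=\pm\delta_3$. Let $t'$ be the time spent in the block. The function equal to $\operatorname{sign}(p)(2t_*-t')$ at the exit, and to $0$ if $t'\ge2t_*$, is continuous. It is close to $\pm2t_*$ on those two faces. By Lemma \ref{essential}, the map $(\mathfrak s,(t'-t_*)/W,\pi)$ is essential on the subset where the exit is through $p=\delta_3$ and $|t'-t_*|\le W$.

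On this subset the passage is much longer than $\log N$, so $pq$ is of the size of the neglected errors. By \eqref{energy}, $\mathfrak s_\ell=o(1)$. The next exit phase is thus
\[
\text{const}-(t'-t_*)\beta-W\delta_4^2\,\mathsf C\mathfrak s+O(1),\qquad\mathfrak s\in\beta^\perp,
\]
where the $O(1)$ is independent of $W$ for large $N_0$. Since $\mathsf C$ is definite, $\beta$ and $\mathsf C\beta^\perp$ span $\R^\ell$. For large $W$, the affine part therefore maps the unit cube onto a set containing a ball of arbitrarily large radius, and in particular a large ball about a lift of $\varphi^{i+1}$. Lemma \ref{essential} gives $X_{i+1}$. This completes the induction. The total time is $O(t_*/\mu)\le I^{-4r}$.

\emph{Removing the truncation.} On the faces $\pi_i=\pm1$, the old $p_i$ has the sign of $\pi_i$ at the last exit. By Lemma \ref{essential}, there is a parameter in $X_J$ for which all old $p_i$ vanish at that time. Once $|p_i|$ exceeds $I^{39r}$ it keeps growing, so this never happens. The truncation is inactive, and we have a true solution.

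Restore the direction of time, and start at the last exit. The first passage then has $\sigma=\mathbf d+o(1)$, and it lasts for a physical time $t_*/\lambda-O(1/\lambda)\ge N$.
\end{proof}

\subsection{The inductive step}
\begin{proposition}\label{step}
Let $u\in C(\R;H^s)$ be a solution of \eqref{pde} attracted by a chart with torus $\mathcal T$, and let $\delta',R>0$. There are a new chart, a solution $u'\in C(\R;H^s)$ attracted by it, a time $T$ and an integer $k$ such that:
\begin{itemize}
\item[(i)] $\|u'(t)-u(t)\|_{H^s}<\delta'$ for $0\le t\le T$;
\item[(ii)] $\operatorname{dist}_{\ell^1}(u'(t),\mathcal T)<\delta'$ for $t\ge T$;
\item[(iii)] $\liminf_{t\to+\infty}|k|^s|u_k'(t)|>R$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose $T$ large. Then $u(T+\cdot)$ is the solution given by Lemma \ref{fiber} for an orbit $v_\infty$ on $\mathcal T$ and some $p^0$ with $|p^0|\ll\delta'$. If there are no hyperbolic variables, take $u(T+\cdot)=v_\infty$ and omit the uses of Lemma \ref{fiber} below.

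Let $\delta>0$ be small. By \eqref{sizes}, at the initial end of the segment,
\[
\sum_{k\in S_1}\langle k\rangle^s|w_k|\le C_{r,s}\,\ell\,\delta_2,
\]
provided $\delta_1$ is small in terms of $\ell$ and the point $x^0$. At the final end, $|k_{b_\ell}|^s|w_{b_\ell}|\gtrsim_s\ell^{s/a}\delta_2$. Since $s>a$, we can choose $\ell$, and then $\delta_1$ and $\delta_2$, so that the first quantity is below $\delta/2$ and the second exceeds $4R$.

Let $v$ be given by Lemma \ref{diffusion}, and express it in the old chart. The modes of $S_0$ contribute $N_0^s\sqrt{I_0}=o(1)$ to $\|z\|_s$. The transformations of Lemmas \ref{birk} and \ref{coupling} have bounded generators of degree at least $3$. So by \eqref{tame},
\[
\sup_{t\ge0}\,(|y|+\|z\|_0)=o(1),\qquad\sup_{t\ge0}\|z\|_s=O(1),\qquad\sup_{0\le t\le N}\|z\|_s\le\delta .
\]
Also $\dot\theta=\xi+o(1)$, and the linear flow on $\mathcal T$ is minimal by (H2). Shifting time by $o(N)$, we may assume that $v\to v_\infty$ in $\ell^1$, locally uniformly in $t$, as $N_0\to\infty$.

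Let $v'$ be given by Lemma \ref{fiber} for $v$ and the same $p^0$. By continuity, $v'(0)\to u(T)$ in $\ell^1$. Apply the weighted bound of that lemma with $\sm(j)=\langle j\rangle^s\min(\langle j\rangle,1/\delta)$. For large $N_0$, the normal coordinates of both $v'(0)$ and $u(T)$ have $\|\cdot\|_\sm$ norm at most $C$, where $C$ depends only on the old chart and $s$. Their parts with $\langle j\rangle\ge1/\delta$ are therefore at most $C\delta$ in $\|\cdot\|_s$. Hence
\[
\limsup_{N_0\to\infty}\|v'(0)-u(T)\|_{H^s}\le C'\delta ,
\]
with $C'$ independent of $\delta$.

Let $u'$ be the solution with $u'(T)=v'(0)$. For small $\delta$ and large $N_0$, continuity of the flow gives (i), and Lemma \ref{fiber} gives (ii). The difference $v'-v$ decays at a rate fixed by the old chart, which is much larger than $\lambda$. So $u'$ is attracted by the new chart.

Finally, let $k=k_{b_\ell}$. On the new torus, the monomials of $\cU$ of momentum $k$ that contain no variable of $S_1$ and no $\zeta$ are rapidly decaying in $N$. By Lemma \ref{birk}(c), $u_k=w_k+o(\sqrt I)$ there. This gives (iii).
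\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start from the solution $u^{(0)}$ of \eqref{pde} with constant datum $c$, which lies on the torus of the first chart. We construct solutions $u^{(J)}$, each attracted by a chart, together with integers $k_j$ and times $t_j$, such that
\begin{equation}\label{ind}
\inf_{t\ge t_j}|k_j|^s|u^{(J)}_{k_j}(t)|>j\qquad(1\le j\le J).
\end{equation}
Suppose that $u^{(J)}$ is given. It accumulates on every point of its torus, so the strict inequalities in \eqref{ind} also hold uniformly on an $\ell^1$ neighborhood of that torus. Apply Proposition \ref{step} with $R=J+1$ and with $\delta'\le2^{-J-2}\delta$ small enough. By (i) and (ii), $u^{(J+1)}$ satisfies the same $J$ inequalities. By (iii), it satisfies one more.

The data $u^{(J)}(0)$ converge in $H^s$ to a datum within $\delta$ of $c$. By continuity of the flow at each fixed time, the corresponding solution satisfies $|k_j|^s|u_{k_j}(t)|\ge j$ for all $t\ge t_j$ and all $j$. In particular, $\|u(t)\|_{H^s}\to\infty$. Returning from \eqref{pde} to \eqref{fnls} only replaces $k_j$ by $-k_j$. Since $c$ and $\delta$ may be arbitrarily small, the theorem follows.
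\end{proof}

\end{document}
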